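\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Tt}{\mathbb T}
\newcommand{\Nn}{\mathbb N}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Bb}{\mathbb B}
\newcommand{\GG}{\mathcal G}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Renormalization of twist maps]{Renormalization of twist maps, real bounds and a converse to Lazutkin's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
KAM theory produces smooth invariant circles of twist maps, but says nothing about the remaining invariant circles, which a priori are only Lipschitz. We describe a renormalization scheme that requires no closeness to an integrable system. It shows that, for any smooth area-preserving twist map and almost every invariant circle in the sense of area, three properties are equivalent: (a) the circle is a KAM circle, (b) it satisfies real a priori bounds at a positive proportion of scales, (c) it has finite total curvature near one recurrent point. As a consequence, in any smooth convex billiard of positive curvature, almost every line tangent to a convex caustic belongs to a KAM circle.
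\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We pursue two aims. One is to set up a renormalization scheme for twist maps which starts from a given invariant circle, however far the map is from being integrable. The other is to use the scheme to find out how much of the set of invariant circles is accounted for by KAM theory.

Khanin, Lopes Dias and Marklof \cite{KLM} proved that renormalization converges to its trivial limit for every Diophantine frequency vector, provided the system is nearly integrable. They also posed the problem of extending the global theorem of Avila and Krikorian \cite{AK}. That theorem states that, for almost every frequency and energy, a smooth one-frequency Schr\"odinger cocycle is either reducible or has a positive Lyapunov exponent, so that critical cocycles occupy no measure. The extension proposed in \cite{KLM} is to more frequencies. Here we keep a single rotation number and pass instead to nonlinear Hamiltonian systems, where the corresponding question is whether critical invariant circles occupy no area.

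Let $\Tt=\Rr/\mathbb Z$ and $\Aa=\{(x,y)\in\Tt\times\Rr: a_-(x)<y<a_+(x)\}$, where $a_\pm$ are continuous or infinite. A \emph{twist map} is a $C^\infty$ area-preserving diffeomorphism $f:(x,y)\mapsto(x_1,y_1)$ of $\Aa$, isotopic to the identity, with
\begin{equation}
b:=\partial x_1/\partial y>0 .
\end{equation}
An \emph{invariant circle} is the invariant graph $\Gamma$ of a continuous function $\gamma$. By Birkhoff's theorem $\gamma$ is Lipschitz, with a uniform constant for the circles in a given compact set \cite{H83}. The map $g(x)=x_1(x,\gamma(x))$ is a bi-Lipschitz circle homeomorphism, with some rotation number $\omega$. We call $\Gamma$ a \emph{KAM circle} if $\omega$ is Diophantine, $\gamma$ is $C^\infty$, and $g$ is $C^\infty$-conjugate to a rotation. A property holds for \emph{almost every invariant circle} if the circles that lack it fill a set of zero area.

Suppose $\omega$ is irrational. Let $\mu$ be the invariant probability measure of $g$, let $p_n/q_n$ be the convergents of $\omega$, and put $\ell_n=|q_n\omega-p_n|$. The points in the support of $\mu$ are called recurrent. For $0<\kappa<1$ define
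\begin{equation}
\Delta_n(\kappa)=\sup\big\{\osc_J\log Dg^i:\ J\text{ an arc},\ \mu(J)\le\ell_n,\ 0\le i\le\kappa q_{n+1}\big\},
\end{equation}
where $\osc$ is the essential oscillation. We say that $\Gamma$ has \emph{real bounds} if there is a set $\NN\subset\Nn$ of positive lower density such that
\begin{equation}\label{RB}
\lim_{\kappa\to0}\ \limsup_{n\in\NN}\ \Delta_n(\kappa)=0 .
\end{equation}
This is an equicontinuity condition on the renormalizations of $g$. The distortion over a full return time $q_{n+1}$ may be large, and nothing is asked of the levels outside $\NN$.

\begin{theorem}\label{thm1}
Let $f$ be a twist map. Almost every invariant circle $\Gamma$ has irrational rotation number, and for almost every $\Gamma$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is a KAM circle;
\item[(ii)] $\Gamma$ has real bounds;
\item[(iii)] $\gamma'$ has bounded variation near some recurrent point.
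\end{itemize}
If $f$ is real-analytic, then so are its KAM circles and their conjugacies.
\end{theorem}

In particular, the non-KAM circles with real bounds fill a set of zero area. There is no perturbative assumption, and no regularity is assumed in the direction transversal to the circles.

Our second theorem needs no a priori bounds at all. Consider the billiard in a convex domain whose boundary is $C^\infty$ and has positive curvature. A \emph{convex caustic} is a compact convex set in the interior of the table whose supporting lines are reflected to supporting lines. We call it a KAM caustic if these lines form a KAM circle; its support function is then $C^\infty$. Lazutkin \cite{Laz} proved that the lines tangent to KAM caustics have positive measure. The following converse holds in the whole table.

\begin{theorem}\label{thm2}
In any such billiard, the lines tangent to convex caustics that are not KAM caustics form a set of measure zero. If the boundary is real-analytic, then the KAM caustics have real-analytic support functions.
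\end{theorem}

\begin{proof}[Outline of the proof of Theorem \ref{thm1}]
A comparison of neighbouring circles shows that almost every circle has an invariant density $\rho\in L^3$. At small scales $\rho$ is therefore nearly constant on most arcs. Real bounds upgrade ``most'' to ``all'' at a positive proportion of scales, which we call flat.

The object we renormalize is the rule that expresses the position of an orbit at an intermediate time in terms of its initial and final positions. For an integrable twist this rule is linear interpolation. One step consists of the following operations.
\begin{enumerate}
\item Use flatness to remove the nonlinear terms of order zero and one in the velocity. These are the only terms that grow when time is extended.
\item Zoom in by a factor $z$, and extend time by a factor $z^{-(r-2)/2}$ by solving a discrete Dirichlet problem. Here $r$ is the number of derivatives in use.
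\item Rescale to the next flat scale.
\end{enumerate}
The third operation costs only a fixed constant, however far away the next flat scale is and whatever happens in between. Since $r$ is arbitrary, the time under control grows faster than any inverse power of the scale. This forces $g$ to be smooth, and the Herman--Yoccoz theorem completes the argument.
\end{proof}

Critical circles appeared in MacKay's renormalization theory \cite{MacKay} as the circles attracted to a nontrivial fixed point. Koch \cite{Koch} established such a fixed point for the golden mean by a computer-assisted proof, and the low regularity of critical circles has been measured numerically \cite{OP}. Rigorous results on the regularity of a given circle are of two kinds. A Diophantine circle whose conjugacy already has many derivatives is smooth \cite{SZ,GL}. At the other end, Arnaud \cite{Ar} showed that a bi-Lipschitz conjugacy makes the circle $C^1$; see \cite{AZ} for Lipschitz foliations. For billiards, Arnold and Bialy \cite{AB} exhibit non-smooth convex caustics and ask how irregular a convex caustic of a regular table can be. Theorem \ref{thm2} answers this up to measure zero. The preprint \cite{OA} derives analyticity from a continuous invariant foliation of a full collar, whereas our circles typically form a Cantor family.

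Several ideas below are borrowed. The plan of combining a measurable conjugacy with Lebesgue density and a priori bounds is that of \cite{AK}. The role of Kotani's theorem \cite{Kot} is played by a mean-square estimate of the kind found in weak KAM theory \cite{EG}. Section \ref{secBV} uses Denjoy's distortion estimate, in the manner of \cite{H79,KO}, and the automorphic measures of \cite{DY}. The induction on scales follows the pattern of regularity proofs in homogenization \cite{AL}.

Two things are not proved here. For cocycles the analogue of \eqref{RB} comes for free, because the base dynamics is a rigid rotation. We do not know whether real bounds hold for almost every invariant circle of a general twist map. Theorem \ref{thm1} shows that this is the only missing ingredient. We also prove nothing about systems with more frequencies.

Section \ref{sec2} constructs the invariant density, and Section \ref{sec3} derives the flat scales from the continued fraction of $\omega$. The renormalization is carried out in Section \ref{sec4}, and the two theorems are deduced in Section \ref{sec5}.

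\section{Invariant circles and their densities}\label{sec2}

\subsection{Definitions}

Fix a lift of $f$, so that rotation numbers are real. The annulus $\Aa$ is exhausted by compact annuli $\Bb$ bounded by two smooth graphs. It is therefore enough to study the family $\GG$ of invariant circles contained in one such $\Bb$. This family is compact in the uniform topology, and $\omega$ is continuous on it. We write $c=\int_\Tt\gamma\,dx$.

The form $y_1dx_1-y\,dx$ is closed and has zero integral over an invariant circle. It thus equals $dS$ for a function $S$ on $\Aa$. For $\Gamma\in\GG$ let $u$ be a primitive of $\gamma$ on $\Rr$, and put
\begin{equation}
D_\Gamma=S-u(x_1)+u(x)+\text{const}.
\end{equation}
Then $dD_\Gamma=(y_1-\gamma(x_1))\,dx_1-(y-\gamma(x))\,dx$ vanishes at the points of $\Gamma$. We choose the constant so that $D_\Gamma=0$ on $\Gamma$.

\begin{lemma}\label{lemD}
There is $C>0$ such that, for all $\Gamma\in\GG$,
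\begin{equation}\label{Dlow}
D_\Gamma(x,y)\ge C^{-1}(y-\gamma(x))^2,\qquad (x,y)\in\Bb .
\end{equation}
If $m$ and $\tilde m$ are invariant probability measures on $\Gamma$ and $\tilde\Gamma\in\GG$, respectively, then
\begin{equation}\label{Did}
\int D_\Gamma\,d\tilde m+\int D_{\tilde\Gamma}\,dm=(c-\tilde c)(\omega-\tilde\omega).
\end{equation}
\end{lemma}

\begin{proof}
The map $f$ preserves each side of $\Gamma$ and is bi-Lipschitz on compact sets, and $\gamma$ is uniformly Lipschitz. Hence $y_1-\gamma(x_1)$ has the sign of $y-\gamma(x)$ and a comparable size. Integrating $\partial_yD_\Gamma=b\,(y_1-\gamma(x_1))$ gives \eqref{Dlow}.

Since $u(x)-cx$ is periodic, $D_\Gamma-D_{\tilde\Gamma}$ equals $-(c-\tilde c)(x_1-x)$ up to a constant and a continuous coboundary. Integrate against $\tilde m$ and against $m$, and subtract.
\end{proof}

\begin{lemma}\label{lemorder}
The circles with rational rotation number fill a set of zero area. Distinct circles with irrational rotation numbers are disjoint.
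\end{lemma}

\begin{proof}
Fix $\Gamma\in\GG$ with rational rotation number. The circles in $\GG$ with the same rotation number fill a compact invariant set. Almost every point of this set is recurrent, hence periodic. By \eqref{Dlow} and \eqref{Did}, these periodic points all lie on $\Gamma$.

Next suppose that two distinct circles with irrational rotation numbers meet. Their intersection is closed and invariant, and its complementary arcs are permuted without periodic ones. The region enclosed between the two graphs over one such arc then has infinitely many disjoint images in $\Bb$. This contradicts the preservation of area.
\end{proof}

\subsection{The density of a typical circle}

\begin{proposition}\label{propL3}
For almost every invariant circle, $\mu=\rho\,dx$ with $\rho\in L^3(\Tt)$, and $\log q_n=O(n)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemorder}, the circles in $\GG$ with irrational rotation number are ordered, and are labelled by the values $c$ in a set $Z\subset\Rr$. By \eqref{Did}, $\omega(c)$ is non-decreasing on $Z$. We extend it to a non-decreasing function on $\Rr$.

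Let $\MM(I)$ be the area of the union of the circles $\Gamma_c$ with $c\in Z\cap I$. The maps $\Gamma\mapsto c$ and $(\Gamma,x)\mapsto(x,\gamma(x))$ are continuous and injective on the Borel family in question, so $\MM$ is a Borel measure. The area between $\Gamma_c$ and $\Gamma_{c'}$ is $|c'-c|$, so $\MM$ is dominated by Lebesgue measure. Hence, for $\MM$-almost every $c\in Z$, the derivative $\omega'(c)$ exists and is finite, and
\begin{equation}\label{dens}
\lim_{c'\downarrow c}\frac{\MM([c,c'])}{c'-c}>0 .
\end{equation}
Fix such a $c$, and let $c'>c$ belong to $Z$. Let $K$ be the union of the circles $\Gamma_e$ with $e\in Z\cap[c,c']$, and let $W(x)$ be the length of its vertical slice over $x$. The area of $K$ is $M=\MM([c,c'])=\int W\,dx$.

Each $\Gamma_e$ is uniquely ergodic. By \eqref{Did}, the time average of $D_{\Gamma_c}+D_{\Gamma_{c'}}$ on $\Gamma_e$ is at most
\[
(e-c)(\omega(e)-\omega(c))+(c'-e)(\omega(c')-\omega(e))\le(c'-c)(\omega(c')-\omega(c)).
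\]
On the other hand, \eqref{Dlow} gives $D_{\Gamma_c}+D_{\Gamma_{c'}}\ge W(x)^2/(2C)$ on $K$. We integrate over $K$ and use the invariance of area, to get
\begin{equation}\label{W3}
1\le\int_\Tt\Big(\frac WM\Big)^3dx\le 2C\,\frac{\omega(c')-\omega(c)}{c'-c}\Big(\frac{c'-c}{M}\Big)^2 .
\end{equation}
The first inequality is Jensen's.

Now let $c'\downarrow c$. The graphs $\Gamma_{c'}$ converge uniformly to $\Gamma_c$, so the normalized area on $K$ converges to the invariant measure on $\Gamma_c$. Thus $(W/M)\,dx\to\mu$ weakly. By \eqref{dens} and \eqref{W3} these densities are bounded in $L^3$, and so $\mu=\rho\,dx$ with $\rho\in L^3$.

The same two formulas give $\omega'(c)>0$. For a non-decreasing function and a null set $E$ we have $\int_{\omega^{-1}(E)}\omega'\,dc=0$. Therefore $\MM(\omega^{-1}(E))=0$. It remains to recall that $\log q_n=O(n)$ for Lebesgue almost every $\omega$ \cite{Kh}.
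\end{proof}

\section{Continued fractions and flat scales}\label{sec3}

In this section and the next, $\Gamma$ is a fixed invariant circle with irrational rotation number, and $\mu=\rho\,dx$ with $\rho\in L^3$. Invariance means that $\rho=(\rho\circ g)\,Dg$ almost everywhere. The map $x\mapsto\mu([0,x])$ semiconjugates $g$ to the rotation by $\omega$. We use the following standard facts \cite{Kh,H79}:
\begin{equation}
\tfrac12<q_{n+1}\ell_n<1,\qquad \ell_{n+2}<\tfrac12\ell_n ,
\end{equation}
and the points $j\omega$, $0\le j<q_{n+1}$, cut $\Tt$ into arcs with lengths in $[\ell_n,2\ell_n)$.

\subsection{Flat scales}

For an arc $J$ let $\rho_J=\mu(J)/|J|$. We call $\lambda>0$ an \emph{$\epsilon$-flat scale} if every arc $J$ with $\mu(J)=2\lambda$ satisfies
\begin{equation}\label{flat}
|J|\le\epsilon\qquad\text{and}\qquad\frac1{|J|}\int_J\Big|\frac\rho{\rho_J}-1\Big|^3dx\le\epsilon^3 .
\end{equation}

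\begin{lemma}\label{lemflat}
If \eqref{RB} holds, then $\rho>0$ almost everywhere. Moreover, for every $\epsilon>0$, the scale $\ell_n/2$ is $\epsilon$-flat for all large $n\in\NN$.
\end{lemma}

\begin{proof}
Given a small $\eta>0$, choose $\kappa$ with $\Delta_n(\kappa)\le\eta$ for all large $n\in\NN$. By the theorems of Lebesgue and Egorov, there are $\delta>0$ and a set $E$ with $\mu(E)>1-\kappa/2$ such that, for $x\in E$ and every arc $I\ni x$ with $|I|\le\delta$,
\[
\rho(x)\ge\delta,\qquad\frac1{|I|}\int_I\Big|\frac\rho{\rho(x)}-1\Big|^3\le\eta^3 .
\]

Let $\mu(J)=\ell_n$. The arcs $g^iJ$, $0\le i\le\kappa q_{n+1}$, are disjoint up to $\mu$-null sets, and their total measure exceeds $\kappa/2$. So one of them, $I=g^iJ$, meets $E$. For large $n$ we have $|I|\le\delta$, since otherwise $\ell_n=\mu(I)\ge(1-\eta)\delta^2$. On $J$,
\[
\frac\rho{\rho_J}=\frac{\rho\circ g^i}{\rho_I}\cdot\frac{|J|\,Dg^i}{|I|},
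\]
and the last factor lies in $[e^{-\eta},e^\eta]$. This gives the second inequality in \eqref{flat}, with $\epsilon=O(\eta)$.

In particular, the set $\{\rho=0\}$ occupies a proportion $O(\eta^3)$ of every arc of measure $\ell_n$. It is therefore null. It follows that the lengths of these arcs tend to zero uniformly.
\end{proof}

\subsection{Circles of finite total curvature}\label{secBV}

\begin{lemma}\label{lemBV}
If $\gamma'$ has bounded variation near a recurrent point, then \eqref{RB} holds with $\NN=\Nn$.
\end{lemma}

\begin{proof}
Since $\det Df=1$, we have
\begin{equation}\label{slope}
g'=\partial_xx_1+b\,\gamma',\qquad \gamma'\circ g=\frac{\partial_yy_1}{b}-\frac1{b\,g'},
\end{equation}
where the coefficients, evaluated at $(x,\gamma(x))$, are Lipschitz in $x$. So $\gamma'$ has bounded variation on an arc if and only if it has bounded variation on the image of that arc. Every orbit enters each neighbourhood of a recurrent point. By compactness, $\gamma'$ has bounded variation on $\Tt$. The same is true of $\varphi=\log g'$, whose total variation we call $V$. We use the right-continuous versions of these functions.

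From \eqref{slope},
\[
\gamma'(gx)-\gamma'(g\tilde x)=\frac{\gamma'(x)-\gamma'(\tilde x)}{g'(x)\,g'(\tilde x)}+O(|x-\tilde x|).
\]
This compares the variation measure of $\gamma'$ on an arc $J$ with that on $gJ$, up to a multiple of Lebesgue measure. If $\nu$ denotes its singular part, we obtain
\begin{equation}\label{auto}
\nu(gJ)\le\nu(J)\,\big(\inf\nolimits_J g'\big)^{-2}.
\end{equation}

We claim that $\nu=0$ and that $E=\{\rho=0\}$ is Lebesgue null. Choose a point $x_0$ where $\mu$ has a positive finite derivative, and where $\nu$ and $1_E\,dx$ have zero derivative. Let $J$ be an open arc centred at $x_0$ with $\mu(J)=3\ell_n$. The arcs $J_j=g^jJ$, $0\le j<q_{n+1}$, cover $\Tt$ with multiplicity at most $4$. Hence $\sum_j\osc_{J_j}\varphi\le4V$, and
\[
e^{-4V}\frac{|J_j|}{|J|}\le\prod_{i<j}\inf_{J_i}g'\le\prod_{i<j}\sup_{J_i}g'\le e^{4V}\frac{|J_j|}{|J|}.
\]
H\"older's inequality gives $\mu(J)^3=\mu(J_j)^3\le|J_j|^2\int_{J_j}\rho^3$. Together with \eqref{auto} this yields
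\[
\nu(\Tt)\le e^{8V}\nu(J)\sum_j\frac{|J|^2}{|J_j|^2}\le4e^{8V}\|\rho\|_{L^3}^3\,\frac{\nu(J)}{|J|}\Big(\frac{|J|}{\mu(J)}\Big)^3 .
\]
Likewise, as $E$ is invariant up to a null set, $|E|\le4e^{4V}|E\cap J|/|J|$. Both bounds tend to zero as $n\to\infty$, which proves the claim.

The variation measure of $\varphi$ is thus absolutely continuous with respect to $\mu$. Suppose $\mu(J)\le\ell_n$ and $i\le\kappa q_{n+1}$. The arcs $g^jJ$, $0\le j<i$, have disjoint interiors and total $\mu$-measure at most $\kappa$. The oscillation of $\log Dg^i$ on $J$ is bounded by the variation of $\varphi$ on their union. This tends to zero with $\kappa$, uniformly in $n$ and $J$.
\end{proof}

\section{Renormalization of twist maps}\label{sec4}

We now assume in addition that $\rho>0$ almost everywhere. Then $g\circ h=h(\,\cdot+\omega)$ for an absolutely continuous homeomorphism $h$, with $h'=1/(\rho\circ h)$. We work in the universal cover of $\Aa$.

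Fix an integer $r\ge6$. The letter $C$ and the symbol $O$ refer to constants that depend only on $f$, $\Gamma$ and $r$.

\subsection{Definitions}

Fix a base point $\theta\in\Rr$ and a scale $0<\lambda<1/2$. We parametrize $\Gamma$ by
\[
p(s)=\big(h(\theta+s\lambda),\,\gamma(h(\theta+s\lambda))\big),
\]
and put $P=p(0)$. Let $x_j(p)$ be the first coordinate of $f^j(p)$. The rescaled positions $\xi_j$ are defined by
\begin{equation}
w_j=x_j(p(1))-x_j(P),\qquad\xi_j(p)=\frac{x_j(p)-x_j(P)}{w_j},
\end{equation}
and the rescaled times $t_j$ by
\begin{equation}
t_0=0,\qquad t_{j+1}-t_j=\frac{b(f^jP)}{w_jw_{j+1}} .
\end{equation}
We write $\xi_j(s)$ for $\xi_j(p(s))$. The \emph{duration} of an integer interval $[m,n]$ is $t_n-t_m$, and $[j,j+1]$ is called a \emph{step}.

Since $w_j\le1$, every step has duration at least $\min_\Gamma b$. Since $g$ is bi-Lipschitz, there is $C_0\ge1$, depending only on $f$ and $\Gamma$, such that
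\begin{equation}\label{C0}
\text{the durations of adjacent steps differ by a factor of at most }C_0 .
\end{equation}
H\"older's inequality gives
\begin{equation}\label{wlow}
w_j\ge C^{-1}\lambda^{3/2}.
\end{equation}

We shall need the linearized dynamics. Take two tangent vectors at a point $p$, and let $\delta_j$ and $\tilde\delta_j$ be the horizontal components of their images under $Df^j$. Their symplectic product equals $(\delta_j\tilde\delta_{j+1}-\delta_{j+1}\tilde\delta_j)/b(f^jp)$ for every $j$. Consequently, if all $\delta_j$ are positive,
\begin{equation}\label{jacobi}
\frac{\tilde\delta_j}{\delta_j}\ \text{ is an affine function of }\tau_j,\qquad\text{where }\ \tau_{j+1}-\tau_j=\frac{b(f^jp)}{\delta_j\delta_{j+1}} .
\end{equation}

\begin{lemma}\label{lemxi}
If $\lambda$ is $\epsilon$-flat and $\epsilon\le1/10$, then for all $\theta$ and $j$
\begin{equation}\label{F12}
\sup_{|s|\le1}|\xi_j(s)-s|\le C\epsilon,\qquad\int_{-1}^1\Big|\frac1{\xi_j'(s)}-1\Big|^2ds\le C\epsilon^2 .
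\end{equation}
\end{lemma}

\begin{proof}
Let $J$ be the arc from $x_j(p(-1))$ to $x_j(p(1))$, and put $\tilde\rho=\rho/\rho_J$. By \eqref{flat} we have $\int_J|\tilde\rho-1|\le\epsilon|J|$. Hence
\[
\big|x_j(p(s))-x_j(P)-s|J|/2\big|\le\epsilon|J| ,
\]
which gives the first estimate. For the second, note that $1/\xi_j'=2w_j\tilde\rho/|J|$ and $ds=2\tilde\rho\,dx/|J|$. Thus $\int|\tilde\rho-1|^2ds\le2(\epsilon^2+\epsilon^3)$.
\end{proof}

\subsection{Regular intervals}

Let $m<n$ and $\pi_{mn}=(\xi_m,\xi_n)$. A \emph{section} for $[m,n]$ over an open square centred at the origin is a smooth map $\sigma_{mn}$ from that square into phase space, with $\sigma_{mn}(0)=P$ and $\pi_{mn}\circ\sigma_{mn}=\mathrm{id}$. Sections have the following lifting property.
\begin{itemize}
\item[(L)] Let $p$ be a continuous map from a connected space into phase space that takes the value $P$. If $\pi_{mn}\circ p$ takes its values in the square, then $p=\sigma_{mn}\circ\pi_{mn}\circ p$.
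\end{itemize}
Indeed, the set where the two sides agree is non-empty and closed. It is also open, because $\sigma_{mn}$ has an open image on which $\pi_{mn}$ is injective.

Let $U=(-1,1)^2$. We call $[m,n]$ \emph{regular} if it has a section over $U$ such that, for $m\le k\le n$, all partial derivatives of $\xi_k\circ\sigma_{mn}$ of orders $1,\dots,r$ are bounded by $2$. The property to be propagated is:
\begin{equation}
\PP(\lambda,T):\quad\text{for every $\theta$, all intervals of duration at most $T$ are regular.}
\end{equation}
It holds vacuously if $T<\min_\Gamma b$.

\begin{lemma}\label{lemshort}
If $\lambda$ is $\epsilon$-flat with $\epsilon$ small enough, then all intervals consisting of one or two steps are regular.
\end{lemma}

\begin{proof}
For one step this follows from $b>0$ and the inverse function theorem.

For two steps, apply \eqref{jacobi} with $\delta_j=Dg^j$, at a point of $\Gamma$ where these derivatives exist. It shows that $\partial x_2/\partial y\ge C^{-1}$, and that $x_1$ has positive partial derivatives as a function of $(x_0,x_2)$. By continuity these derivatives are non-negative, and the bound on $\partial x_2/\partial y$ holds, at all points of $\Gamma$. So $(x_0,x_2)$ are coordinates, with uniform bounds, on a ball of fixed radius about each point of $\Gamma$.

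The numbers $w_0,w_1,w_2$ are comparable and at most $\epsilon$. Hence the derivatives of orders $2,\dots,r$ of $\xi_1$, as a function of $(\xi_0,\xi_2)$, are $O(\epsilon)$. This function takes the value $0$ at $(0,0)$ and the value $1$ at $(1,1)$. Its two first derivatives at the origin are therefore non-negative with sum $1+O(\epsilon)$.
\end{proof}

\subsection{Elimination of the relevant terms}

Let $0<z\le1/4$. For an interval $[m,n]$ with a section over $zU$ or a larger square, and for $m\le k\le n$, define the rescaled nonlinearity $E_{mkn}$ by
\begin{equation}\label{defE}
z^{-1}\xi_k\big(\sigma_{mn}(zu,zv)\big)=au+(1-a)v+E_{mkn}(u,v),\qquad a=\frac{t_n-t_k}{t_n-t_m}.
\end{equation}
It vanishes at the origin.

\begin{lemma}\label{lemE}
There is $\epsilon(z)>0$ with the following property. If $\lambda$ is $\epsilon(z)$-flat and $[m,n]$ is regular, then on $[-3,3]^2$
\begin{equation}\label{Estruct}
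E_{mkn}(u,v)=z\,(u-v)^2Q(u,v)+E'(u,v),
\end{equation}
with $\|Q\|_{C^r}\le C$ and $\|E'\|_{C^r}\le Cz^{r-1}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be $\epsilon$-flat, and put $F(u,v)=\xi_k(\sigma_{mn}(u,v))-au-(1-a)v$ on $U$. By \eqref{F12} and (L), the point $p(s)$ lies on the section when $|s|\le1/2$.

For almost every $s$ the curve $p$ is differentiable at $s$, and all the numbers $\psi_j=\xi_j'(s)$ are positive. Apply \eqref{jacobi} with $\delta_j=w_j\psi_j$. At the point $(\xi_m(s),\xi_n(s))$ we get
\[
\nabla(\xi_k\circ\sigma_{mn})=\Big(\hat a\,\frac{\psi_k}{\psi_m},\ (1-\hat a)\frac{\psi_k}{\psi_n}\Big),\qquad\hat a=\frac{\tau_n-\tau_k}{\tau_n-\tau_m},
\]
where
\[
\tau_{j+1}-\tau_j=(t_{j+1}-t_j)\,\frac{1+O(\epsilon)}{\psi_j\psi_{j+1}} .
\]
By \eqref{F12} and the Cauchy--Schwarz inequality,
\[
\int_{-1/2}^{1/2}\ \sum_{m\le j<n}\big|(\tau_{j+1}-\tau_j)-(t_{j+1}-t_j)\big|\,ds\le C\epsilon\,(t_n-t_m).
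\]
So, outside a set of values of $s$ of measure $O(\sqrt\epsilon)$, the quantities $\hat a-a$, $\psi_m-1$, $\psi_k-1$ and $\psi_n-1$ are all $O(\sqrt\epsilon)$. The second derivatives of $F$ are bounded, and $(\xi_m(s),\xi_n(s))=(s,s)+O(\epsilon)$. We conclude that
\[
|\nabla F(s,s)|\le C\sqrt\epsilon\qquad\text{for all }|s|\le1/2 .
\]

The function $s\mapsto\nabla F(s,s)$ has $r-1$ bounded derivatives. By interpolation, its derivatives at $0$ of order at most $r-2$ tend to zero with $\epsilon$, uniformly in all the data. Together with $F(0)=0$, these derivatives determine the Taylor polynomial of $F$ of degree $r-1$ modulo $(u-v)^2$. That polynomial is therefore the sum of a multiple of $(u-v)^2$ with bounded coefficients and a polynomial whose coefficients tend to zero with $\epsilon$.

Now $E_{mkn}=z^{-1}F(z\,\cdot)$. The multiple of $(u-v)^2$ gives the first term of \eqref{Estruct}. The Taylor remainder contributes $O(z^{r-1})$ in $C^r$. So does the small polynomial, once $\epsilon$ is small in terms of $z$.
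\end{proof}

We take $\epsilon(z)$ so small that Lemma \ref{lemshort} applies, and that \eqref{F12} gives
\begin{equation}\label{F1z}
|\xi_j(s)-s|\le z/4,\qquad|s|\le1 .
\end{equation}

\subsection{Extension of time}

Put $\Lambda=z^{-(r-2)/2}$.

\begin{lemma}\label{lemext}
Let $z$ be small enough, let $\lambda$ be $\epsilon(z)$-flat, and assume $\PP(\lambda,T)$. Then every interval $[m,n]$ of duration at most $\Lambda T$ has a section over $zU$, and
\begin{equation}\label{Esmall}
\|E_{mkn}\|_{C^r(U)}\le Cz,\qquad m\le k\le n .
\end{equation}
\end{lemma}

\begin{proof}
For regular intervals this follows from Lemma \ref{lemE}. We may thus assume that $t_n-t_m>T$.

\emph{Subdivision.} Let $T'=T/(6C_0^2)$. Starting from $m$, end a block as soon as its duration reaches $T'$. If an incomplete block remains at the end, merge it with its predecessor. This gives $m=k_0<\dots<k_L=n$.

Each block has duration at least $T'$. By \eqref{C0}, it either is a single step or has duration at most $3C_0T'$. A single step adjacent to a block of the second kind has duration at most $3C_0^2T'$. So two adjacent blocks either are both single steps, or have total duration at most $T$. It follows that all blocks, and all unions of two adjacent blocks, are regular. If $L=1$ we are done, so let $L\ge2$.

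The normalized durations $e_i=(t_{k_{i+1}}-t_{k_i})/(t_n-t_m)$ satisfy
\begin{equation}\label{ei}
\sum_ie_i=1,\qquad e_i\ge\frac1{C\Lambda},\qquad C^{-1}\le\frac{e_i}{e_{i-1}}\le C,\qquad L\le C\Lambda .
\end{equation}

\emph{The Dirichlet problem.} Given $(u,v)\in U$, we look for $\zeta=(\zeta_0,\dots,\zeta_L)$ with $\zeta_0=u$, $\zeta_L=v$ and
\begin{equation}\label{three}
z\zeta_i=\xi_{k_i}\big(\sigma_{k_{i-1}k_{i+1}}(z\zeta_{i-1},z\zeta_{i+1})\big),\qquad0<i<L .
\end{equation}
In terms of the slopes $d_i=(\zeta_{i+1}-\zeta_i)/e_i$, this reads
\[
d_i-d_{i-1}=R_i(\zeta):=-\Big(\frac1{e_{i-1}}+\frac1{e_i}\Big)E_{k_{i-1}k_ik_{i+1}}(\zeta_{i-1},\zeta_{i+1}).
\]
We use the norm $\|\zeta\|=\max_i\max(|\zeta_i|,|d_i|)$. The functional $\zeta\mapsto\zeta_{i+1}-\zeta_{i-1}$ has norm at most $e_{i-1}+e_i$. By \eqref{Estruct} and \eqref{ei}, on the ball $\|\zeta\|\le3$ we have
\[
\sum_i\|R_i\|_{C^r}\le C\sum_i\Big(z\,e_i+\frac{z^{r-1}}{e_i}\Big)\le C\big(z+\Lambda^2z^{r-1}\big)\le Cz .
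\]

For given numbers $R_i$, the linear problem $d_i-d_{i-1}=R_i$ with zero boundary values has a unique solution. Its norm is at most $\sum_i|R_i|$, because $\sum_ie_id_i=0$. The linear interpolation $\zeta^0(u,v)$ of the boundary values has norm at most $2$. Our problem therefore takes the form
\[
\zeta=\zeta^0(u,v)+\Phi(\zeta),\qquad\Phi(0)=0,\qquad\|\Phi\|_{C^r}\le Cz .
\]
For small $z$, the contraction principle gives a smooth solution $\zeta(u,v)$ with $\zeta(0)=0$ and $\|\zeta-\zeta^0\|_{C^r}\le Cz$. The constant does not depend on $L$.

\emph{Gluing.} Let $p_i=\sigma_{k_{i-1}k_{i+1}}(z\zeta_{i-1},z\zeta_{i+1})$ for $0<i<L$. By \eqref{three} and (L),
\[
p_i=\sigma_{k_{i-1}k_i}(z\zeta_{i-1},z\zeta_i)=\sigma_{k_ik_{i+1}}(z\zeta_i,z\zeta_{i+1}).
\]
Hence all the $p_i$ coincide, and their common value defines $\sigma_{mn}(zu,zv)$. We have proved \eqref{Esmall} for $k=k_i$. For $k$ inside a block, it follows by composing with \eqref{defE} for that block and using Lemma \ref{lemE}.
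\end{proof}

From now on $z$ is so small that Lemma \ref{lemext} holds, and that the bound in \eqref{Esmall} is at most $1/(400C_0)$.

\subsection{Rescaling}

In the next statement the new scale $\lambda'$ may be arbitrarily small, and it need not be flat.

\begin{proposition}\label{propstep}
Let $\lambda$ be $\epsilon(z)$-flat and assume $\PP(\lambda,T)$. Then $\PP(\lambda',T^*)$ holds for every $\lambda'\le z\lambda/4$, with
\begin{equation}
T^*=\frac{\Lambda T}{250\,C_0^2}.
\end{equation}
\end{proposition}

\begin{proof}
Primes refer to the scale $\lambda'$. Let $z_j=w_j'/w_j=\xi_j(\lambda'/\lambda)$. By \eqref{F1z} we have $0<z_j\le z/2$. By (L), the point $p(\lambda'/\lambda)$ lies on the section of every interval $[m,n]$ of duration at most $\Lambda T$. Hence
\begin{equation}\label{zlin}
|z_k-az_m-(1-a)z_n|\le\frac{\max(z_m,z_n)}{200\,C_0},
\end{equation}
with $a$ as in \eqref{defE}.

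Let $[j,l]$ have duration at most $T^*$ at the scale $\lambda'$. Since $w'\le w$, the same is true at the scale $\lambda$, which we use in what follows.

Put $D=\Lambda T/(5C_0)$. Extend $[j,l]$ on each side until the added duration first reaches $D$. By \eqref{C0}, each added duration is at most $2C_0D$. The resulting interval $[m,n]$ thus has duration between $2D$ and $\Lambda T$.

As $k$ ranges over $[j,l]$, both $a$ and $1-a$ are at least $1/(5C_0)$, and $a$ varies by at most $T^*/(2D)=1/(100C_0)$. Write $M=\max(z_m,z_n)$. By \eqref{zlin}, the numbers $z_k$, $j\le k\le l$, exceed $M/(6C_0)$ and differ from each other by at most $M/(50C_0)$. Their ratios are therefore at most $3/2$.

Now $\sigma'(u,v)=\sigma_{jl}(z_ju,z_lv)$ is a section over $U$ at the scale $\lambda'$, and
\[
\xi_k'\circ\sigma'(u,v)=\frac z{z_k}\,\tilde\xi_k\Big(\frac{z_j}zu,\frac{z_l}zv\Big),
\]
where $\tilde\xi_k$ is the left side of \eqref{defE} for the interval $[j,l]$. Each derivative of order between $1$ and $r$ is bounded by $\frac32(1+\frac1{400})\le2$. So $[j,l]$ is regular at the scale $\lambda'$.
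\end{proof}

\subsection{Convergence of renormalization}

\begin{theorem}\label{thmsmooth}
Suppose there are $K>0$ and $\epsilon_i$-flat scales $\lambda_i$ such that
\begin{equation}\label{scales}
\epsilon_i\to0,\qquad\lambda_{i+1}\le\lambda_i/2,\qquad\lambda_i\ge e^{-Ki}.
\end{equation}
Then $\gamma$ and $g$ are $C^\infty$.
\end{theorem}

\begin{proof}
Take $r$ so large that $B=r/(6K)>3$. Then take $z=2^{2-\nu}$, with the integer $\nu$ so large that $\Lambda/(250C_0^2)\ge2^{\nu r/4}$. In this proof constants may also depend on $z$ and $K$.

For large $i$, Proposition \ref{propstep} leads from the scale $\lambda_{\nu i}$ to the scale $\lambda_{\nu(i+1)}$, and multiplies $T$ by at least $2^{\nu r/4}$. We start from any $T<\min_\Gamma b$. Since $\frac14\log2>\frac16$, we obtain for all large $i$
\begin{equation}
\PP(\lambda,T)\quad\text{with}\quad\lambda=\lambda_{\nu i}\ge N^{-1},\quad T=N^B,\quad N=e^{K\nu i}.
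\end{equation}
By \eqref{wlow}, we have $w_j\ge C^{-1}N^{-3/2}$ at this scale, and each step has duration at most $CN^3$.

Fix $\theta$. Let $n_l$ be the largest integer with $t_{n_l}\le4^{-l}T$. We use those indices $l=0,\dots,l_*$ for which $4^{-l}T$ is at least ten times the bound $CN^3$ on the steps. Then
\[
t_{n_{l+1}}\le\tfrac13\,t_{n_l},\qquad2^{-l_*}\le CN^{(3-B)/2}.
\]

For $|s|\le z/2$ we compare $p(s)$ with $\hat p(s)=\sigma_{0n_0}(\xi_0(s),0)$. By \eqref{F1z} and \eqref{Esmall}, both points satisfy $|\xi_k|<z$ for $0\le k\le n_0$. By (L), both lie on the section of each interval $[0,n_l]$. They have the same coordinate $\xi_0$. So \eqref{Esmall} shows that the differences $\delta_k=|\xi_k(p(s))-\xi_k(\hat p(s))|$ obey
\[
\delta_k\le\Big(\frac{t_k}{t_{n_l}}+\frac1{400}\Big)\delta_{n_l},\qquad0\le k\le n_l .
\]
Thus $\delta_{n_{l+1}}\le\delta_{n_l}/2$, and finally $\delta_1\le CN^{(3-B)/2}$.

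Let $G$ be the function that expresses $x_1(\hat p(s))$ in terms of $x_0(\hat p(s))$. It is smooth, and its domain contains the interval $|x-h(\theta)|\le zw_0/4$. On this interval
\begin{equation}\label{approx}
|g-G|\le CN^{(3-B)/2},\qquad|D^rG|\le Cw_0^{-r}\le CN^{3r/2}.
\end{equation}

Given a small $\eta>0$, choose $i$ with $N^2\le\eta^{-1}\le CN^2$. Then $r\eta\le zw_0/4$. By \eqref{approx}, the $r$th difference of $g$ with increment $\eta$, taken at the arbitrary point $h(\theta)$, is at most
\[
C\eta^{(B-3)/4}+C\eta^{r/4}.
\]
By the characterization of H\"older classes through finite differences \cite[Chapter 2]{DL}, $g$ is $C^\beta$ for every $\beta<\frac14\min(B-3,r)$. As $r$ is arbitrary, $g$ is $C^\infty$. So is $\gamma$, by the implicit function theorem applied to $x_1(x,\gamma(x))=g(x)$.
\end{proof}

\section{Smooth conjugacy to a rotation}\label{sec5}

\subsection{Twist maps}

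We quote two results.
\begin{itemize}
\item[(A)] A $C^\infty$ orientation-preserving circle diffeomorphism with Diophantine rotation number is $C^\infty$-conjugate to a rotation \cite{H79,Y}.
\item[(B)] Let a real-analytic exact symplectic map have a $C^\infty$ parametrized Lagrangian invariant torus on which it acts as a Diophantine translation, with non-degenerate average twist. Then the parametrization is real-analytic \cite{GL}.
\end{itemize}
For a KAM circle the average twist is, up to sign, the mean of $b/(h'\,h'(\cdot+\omega))$, which is positive. So (B) applies.

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lemorder} and Proposition \ref{propL3}, we may assume that $\omega$ is irrational, that $\rho\in L^3$, and that $\log q_n=O(n)$. Clearly (i) implies (iii), and (iii) implies (ii) by Lemma \ref{lemBV}.

Assume (ii). Let $n_i$ run through every second element of $\NN$, and put $\lambda_i=\ell_{n_i}/2$. Then $\lambda_{i+1}\le\lambda_i/2$. Since $\NN$ has positive lower density, $n_i=O(i)$, and so $\log(1/\lambda_i)=O(i)$. By Lemma \ref{lemflat}, $\rho>0$ almost everywhere and these scales satisfy \eqref{scales}. Theorem \ref{thmsmooth} shows that $\gamma$ and $g$ are $C^\infty$. Being bi-Lipschitz, $g$ is a diffeomorphism.

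The denominators $q_n$ grow at least exponentially, so $\log q_{n+1}=O(n)=O(\log q_n)$. Hence $\omega$ is Diophantine, and (A) gives (i). The last assertion follows from (B).
\end{proof}

\subsection{Billiards}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $e(x)=(\cos2\pi x,\sin2\pi x)$. We label by $(x,y)$ the line $\{X:X\cdot e(x)=y\}$, oriented by $e(x+\frac14)$. If $H$ is the support function of the table, the lines that cross its interior form the annulus $-H(x+\frac12)<y<H(x)$. The billiard map is a diffeomorphism of this annulus which preserves $dx\wedge dy$ \cite{Tab}. It is real-analytic if the boundary is.

Move a line parallel to itself. The point of reflection moves along the boundary with non-zero speed. The tangent there turns at a non-zero rate, because the curvature is positive, and the reflected line turns at twice this rate. Thus $\partial x_1/\partial y\ne0$. After replacing $y$ by $-y$ if necessary, the billiard map is a twist map.

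The supporting lines that have a convex caustic on their left form an invariant circle, namely the graph of its support function $\gamma$. Convexity means that $\gamma''+4\pi^2\gamma$ is a positive measure. Hence $\gamma'$ has bounded variation, and condition (iii) of Theorem \ref{thm1} holds whenever the rotation number is irrational. So almost every such circle is a KAM circle. The lines that have the caustic on their right are obtained by reversing orientation, which preserves measure.
\end{proof}

The proof uses convexity only to know that $\gamma''+4\pi^2\gamma$ is a finite measure. Theorem \ref{thm2} therefore also holds for non-convex caustics that have finite length in this sense.

\end{document}
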